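\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,mathtools,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\T{\mathbb{T}}
\newcommand\F{\mathbb{F}}
\newcommand\cP{\mathcal{P}}
\newcommand\cT{\mathcal{T}}
\newcommand\cG{\mathcal{G}}
\newcommand\cN{\mathcal{N}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cD{\mathcal{D}}
\newcommand\ZZ{\mathrm{Z}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Quad{\operatorname{Quad}}
\newcommand\wt{\operatorname{wt}}
\newcommand\Alt{{\textstyle\bigwedge^2}}

\begin{document}

\title[Pontryagin duality of every order]{A Pontryagin duality of every order for Host--Kra systems}
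\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a countable abelian group. Ergodic $\Gamma$-systems of order $1$ are classified by the countable subgroups of the dual group $\hat\Gamma$. We extend this duality to every order $k$. The dual of a pointed system is an algebraic object, its \emph{spectrum}, which consists of $k$ groups of polynomial phases on covers of $\Gamma$. Every spectrum occurs, the spectrum determines the system, and factor maps correspond to inclusions of spectra. For $k=2$ we compute the relevant group by an exact sequence involving the exterior square of the group of eigenvalues. This gives the second-order Pontryagin duality asked for by Jamneshan, Shalom and Tao. As an application, the Conze--Lesigne equation holds for all $\Gamma$-systems of order $2$ if and only if $\Gamma$ has bounded exponent.
\end{abstract}

\maketitle

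\section{Introduction}

Let $\Gamma$ be a countable abelian group, and let $\T=\R/\Z$. An ergodic probability-preserving $\Gamma$-system $X$ has a tower of Host--Kra--Ziegler factors
$$\ZZ^1(X)\leq \ZZ^2(X)\leq\dots\leq X,$$
which govern its multiple ergodic averages and its uniformity seminorms \cite{hk,ziegler,btz}. Each $\ZZ^j(X)$ is an extension of $\ZZ^{j-1}(X)$ by a compact abelian group $K_j$, the $j^{\mathrm{th}}$ \emph{structure group}. We say that $X$ has \emph{order at most $k$} if $X=\ZZ^k(X)$. All systems in this paper are separable.

A structure theorem shows that such systems can be built in a certain way. A classification says in addition which systems exist, when two of them are isomorphic, and when one is a factor of another. The purpose of this paper is to give a classification for all $\Gamma$ and all $k$.

\subsection{Structure theorems and the classification problem}

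The model is the case $k=1$.

\begin{theorem}[Halmos--von Neumann \cite{hvn}]\label{hvn-thm}
Assigning to a system its group of eigenvalues gives a bijection from isomorphism classes of ergodic $\Gamma$-systems of order at most $1$ to countable subgroups $E\leq\hat\Gamma$. The system attached to $E$ is a rotation on $\hat E$, and factors correspond to subgroups.
\end{theorem}

Abramov \cite{abramov} extended this theorem to totally ergodic $\Z$-systems generated by polynomial phases, and Parry \cite{parry} treated ergodic nilflows and unipotent affine maps. For general systems of order $k\geq2$ there are many structure theorems. When $\Gamma=\Z$ these systems are inverse limits of nilsystems \cite{hk,ziegler}. When $\Gamma$ has bounded exponent they are factors of towers of polynomial cocycles \cite{btz,towers}. For every $\Gamma$ they are translation actions on compact nilspaces \cite{cs}. Systems of order $2$, called \emph{Conze--Lesigne systems}, are inverse limits of translational systems on locally compact $2$-step nilpotent groups, by the theorem of Jamneshan, Shalom and Tao \cite[Theorem 1.8]{jst}.

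In \cite[\S1.6]{jst} those authors ask for an analogue of Theorem \ref{hvn-thm} in order $2$. They want algebraic data that determine a Conze--Lesigne system, from which its properties can be read off, and which account for their structure theorem. We construct such data, in all orders at once.

\subsection{Spectra}

The function $\alpha n\lfloor\beta n\rfloor$ is not a polynomial on $\Z$. However, it is one branch of the polynomial $\alpha n(\beta n-t)$ on the group $\{(n,t)\in\Z\times\R: t=\beta n \bmod 1\}$. Our definition iterates this operation of adjoining a real lift of a known phase.

\begin{definition}[Frames and phases]\label{phase-def}
A \emph{frame} is a set $S\subset\Gamma\times\R^I$ containing the origin $o$, where each $i\in I$ has an integer weight $\wt(i)\geq1$. We write its points as $(\gamma,t)$.
\begin{itemize}
\item[(i)] A \emph{polynomial of weight $\leq d$} is a real polynomial in finitely many $t_i$ whose monomials have total weight at most $d$. Let $\cT_d(S)$ be the group of functions $S\to\T$ obtained by reducing these modulo $1$.
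\item[(ii)] Let $\cG(S)$ be the group of bijections of $S$ of the form
$$g(\gamma,t)=\big(\gamma+\gamma_g,\ (t_i+p_i(t))_{i\in I}\big),$$
with $\gamma_g\in\Gamma$ and $p_i$ of weight $\leq\wt(i)-1$. Let $\cN(S)$ be the subgroup where $\gamma_g=0$.
\item[(iii)] An \emph{$n$-cube} in $S$ is a map $\{0,1\}^n\to S$ whose $\Gamma$-coordinate is affine and whose $i^{\mathrm{th}}$ coordinate is a polynomial of degree at most $\wt(i)$, for each $i$.
\item[(iv)] For $d\geq1$, a \emph{phase of degree $\leq d$} is a function $q\colon S\to\T$ that depends on $\gamma$ and finitely many $t_i$, has vanishing alternating sum on every $(d+1)$-cube, and obeys
\begin{equation}\label{eigen}
q\circ g-q\in\cT_{d-1}(S)\qquad\text{for all }g\in\cG(S).
\end{equation}
These form a group $\cP_d(S)$ containing $\cT_d(S)$. We let $\cP_0(S)$ be the constants.
\end{itemize}
\end{definition}

Condition \eqref{eigen} plays the role of the eigenvalue equation. The group $\cT_d(S)$ consists of the phases that carry no new information.

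\begin{definition}[Spectra]\label{spec-def}
A \emph{spectrum of order $k$} is a sequence of groups $P=(P_1,\dots,P_k)$, with associated frames $S_0=\Gamma,S_1,\dots,S_k$, such that for $1\leq j\leq k$:
\begin{itemize}
\item[(i)] $\cT_j(S_{j-1})\leq P_j\leq\cP_j(S_{j-1})$, and $D_j\coloneqq P_j/\cT_j(S_{j-1})$ is countable;
\item[(ii)] $P_j\cap\cP_{j-1}(S_{j-1})\subset\cT_j(S_{j-1})$;
\item[(iii)] with $I_j\coloneqq\{q\in P_j:q(o)=0\}$ given weight $j$, we have
$$S_j=\{(s,t)\in S_{j-1}\times\R^{I_j}: t_q=q(s)\bmod 1\text{ for all }q\in I_j\}.$$
\end{itemize}
We call $S\coloneqq S_k$ the frame of $P$. We write $P'\leq P$ if, successively for $j=1,\dots,k$, the pullback of $P'_j$ under the coordinate projection $S_{j-1}\to S'_{j-1}$ is contained in $P_j$.
\end{definition}

No topology or measure enters these definitions. A spectrum of order $1$ is a group $P_1=\T+E$ of affine maps on $\Gamma$, with $E\leq\hat\Gamma$ countable.

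Let $\bar S\subset\R^I$ be the set of points at which every polynomial that is integer-valued on $S$ takes an integer value. The group $\cG(S)$ acts on $\bar S$ by its defining formulas, and we put
$$X(P)\coloneqq\bar S/\cN(S),$$
with the image of $0$ as base point. For $\tau\in\bar S$ and $q\in P_j$, the \emph{translate} $q^\tau$ is given by
\begin{equation}\label{rebase}
q^\tau(\gamma_g,\ g\tau-\tau)\coloneqq(q\circ g-q)(\tau),\qquad g\in\cG(S).
\end{equation}
The right-hand side makes sense by \eqref{eigen}. We will see that these functions are well defined, and that together with the constants they form a spectrum $P^\tau$.

\subsection{Main result}

\begin{theorem}[Duality in order $k$]\label{main}
Let $\Gamma$ be a countable abelian group and $k\geq1$.
\begin{itemize}
\item[(i)] For every spectrum $P$ of order $k$, the space $X(P)$ is compact and metrizable. The group $\Gamma=\cG(S)/\cN(S)$ acts on it with a unique invariant probability measure, and the resulting system is ergodic of order at most $k$.
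\item[(ii)] Every ergodic $\Gamma$-system of order at most $k$ is isomorphic to some $X(P)$.
\item[(iii)] We have $\ZZ^j(X(P))=X(P_1,\dots,P_j)$, and $K_j$ is the Pontryagin dual of $D_j$.
\item[(iv)] There is a continuous factor map $X(P)\to X(P')$ preserving base points if and only if $P'\leq P$.
\item[(v)] Measurable factor maps $X(P)\to X(P')$ correspond bijectively to $\cN(S')$-orbits of points $\tau\in\bar S'$ with $(P')^\tau\leq P$. The two systems are isomorphic if and only if $P=(P')^\tau$ for some $\tau$.
\end{itemize}
\end{theorem}

By a \emph{nilsystem} we mean a translation action on a filtered nilmanifold $G/\Lambda$, where the Lie group $G$ may be disconnected.

\begin{corollary}[Dictionary in order $k$]\label{dict}
Let $X=X(P)$.
\begin{itemize}
\item[(i)] $K_j$ is connected, totally disconnected, or Lie if and only if $D_j$ is torsion-free, torsion, or finitely generated, respectively.
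\item[(ii)] $X$ is a nilsystem if and only if all the $D_j$ are finitely generated.
\item[(iii)] $X$ is an inverse limit of nilsystems if and only if every element of every $D_j$ comes from a spectrum $P'\leq P$ with all $D'_i$ finitely generated.
\end{itemize}
\end{corollary}

\subsection{The Conze--Lesigne case}

For $k=2$ everything can be made explicit. Given a countable group $E\leq\hat\Gamma$, put $Z=\hat E\subset\T^E$. The frame of $E$ is the abelian group
$$\tilde\Gamma=\{u=(\gamma_u,t(u))\in\Gamma\times\R^E: t_a(u)=a(\gamma_u)\bmod1\text{ for all }a\in E\}.$$
Define the \emph{second-order dual group}
$$\cQ(E)\coloneqq\cP_2(\tilde\Gamma)/\cT_2(\tilde\Gamma).$$
Its elements are quadratic functions on $\tilde\Gamma$, depending on $\gamma$ and finitely many $t_a$, whose derivatives are real affine functions of $t$. They are taken modulo real quadratic functions of $t$. The phases of degree $1$ give a subgroup $\hat\Gamma/E\leq\cQ(E)$.

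For $q\in\cP_2(\tilde\Gamma)$ put $B_q(u,v)=q(u+v)-q(u)-q(v)+q(0)$. Since $B_q(u,\cdot)\in\cT_1(\tilde\Gamma)$, it can be evaluated at any lift $\tau\in\R^E$ of a point $z\in Z$. The class of the character $B_q(\cdot,\tau)$ defines a homomorphism
$$c_z\colon\cQ(E)\to\hat\Gamma/E.$$
Let $\Quad_E(\Gamma)$ be the group of quadratic maps $\Gamma\to\T$ whose derivatives lie in $\T+E$. Let $\Quad(Z)$ be the subgroup of those that extend continuously to $Z$.

\begin{theorem}[Second-order Pontryagin duality]\label{second}
Let $\Gamma$ be a countable abelian group.
\begin{itemize}
\item[(i)] The Conze--Lesigne $\Gamma$-systems are, up to isomorphism, the systems $X(E,D)$ attached to countable groups $E\leq\hat\Gamma$ and $D\leq\cQ(E)$ with $D\cap(\hat\Gamma/E)=0$. Here $X(E,D)=Z\rtimes_\rho\hat D$ for a cocycle $\rho$, and $Z$ is its Kronecker factor.
\item[(ii)] $X(E',D')$ is a factor of $X(E,D)$ if and only if $E'\leq E$ and, for some $z\in\hat E'$, the group $\{d+c_z(d):d\in D'\}$ maps into $D$. The two are isomorphic if and only if $E'=E$ and this group equals $D$ for some $z$.
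\item[(iii)] There is an exact sequence
$$0\to\Quad_E(\Gamma)/\Quad(Z)\to\cQ(E)\xrightarrow{\ \omega\ }\Alt E .$$
An element $\sum_i a_i\wedge b_i$ lies in the image of $\omega$ if and only if there is a homomorphism $h\colon\tilde\Gamma\to E$ such that, for all $u,v\in\tilde\Gamma$,
\begin{equation}\label{skew}
h(u)(\gamma_v)-h(v)(\gamma_u)=\sum_i\big(t_{a_i}(u)t_{b_i}(v)-t_{b_i}(u)t_{a_i}(v)\big)\bmod 1.
\end{equation}
\item[(iv)] $X(E,D)$ is generated by polynomials of degree at most $2$ if and only if $\omega(D)=0$.
\item[(v)] The cocycle $\rho$ obeys the Conze--Lesigne equation if and only if, for each $z\in Z$, the map $c_z\colon D\to\hat\Gamma/E$ lifts to a homomorphism $D\to\hat\Gamma$. This is the case whenever $D$ is a direct sum of cyclic groups.
\end{itemize}
\end{theorem}

The \emph{Conze--Lesigne equation} asserts that for each $z$, the cocycle $\rho(\cdot+z)-\rho$ is cohomologous to a homomorphism $\Gamma\to\hat D$. It says that every rotation of $Z$ lifts to the $2$-step nilpotent Host--Kra group of the system.

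The structure theorem of \cite{jst} now corresponds to writing $D$ as an increasing union of finitely generated groups $D_n$. Each $X(E,D_n)$ obeys the Conze--Lesigne equation by (v), so it is a translational system by \cite[Proposition 4.4]{jst}. The duality also shows exactly when the equation holds without passing to such factors.

\begin{corollary}\label{bounded}
The following are equivalent:
\begin{itemize}
\item[(i)] Every Conze--Lesigne $\Gamma$-system obeys the Conze--Lesigne equation over its Kronecker factor.
\item[(ii)] $\Gamma$ has bounded exponent.
\end{itemize}
\end{corollary}

For $k\geq3$ the groups $\cP_k/\cT_k$ are given by the difference conditions of Definition \ref{phase-def}. We do not have a closed formula for them comparable to Theorem \ref{second}(iii).

\subsection{Overview of proof}

We pass to topological models, using the theorem of Candela and Szegedy \cite{cs} and the unique ergodicity theorem of Ackelsberg, Jamneshan and Shalom \cite{ajs}. In Section \ref{spec-sec} we attach a spectrum to a pointed system by induction on the order. The main point is that finitely many coordinates of the frame describe a free nilspace covering a finite rank factor of the system. Extensions of free nilspaces split, by a theorem of Candela, Gonz\'alez-S\'anchez and Szegedy \cite{free}, and so every character of the next structure group is represented by a phase. In Section \ref{concl-sec} we go in the other direction and build a circle bundle from a phase. Section \ref{cl-sec} treats order $2$, and Section \ref{ex-sec} gives examples.

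Several ideas have earlier sources. Finite rank nilspaces are presented as quotients of free nilspaces in \cite{free,embed}. Those presentations involve choices, whereas our covers are canonical and record the action of $\Gamma$. Describing abelian extensions by groups of cocycle classes goes back to Mackey and Zimmer \cite{zimmer}. Phases on covers are a global form of locally polynomial phases on Bohr sets \cite{gt} and of generalized polynomials \cite{bl,leibman}. The groups $D_j$ are relatives of the symbols of nilcharacters in \cite{gtz} and of the higher dual groups in \cite{szegedy}.

\section{Notation and background}\label{bg-sec}

Let $X$ be a minimal $\Gamma$-system on a compact metrizable space. Its set $C^n(X)$ of \emph{$n$-cubes} is the closure of the set of configurations $(T^{\epsilon\cdot h}x)_{\epsilon\in\{0,1\}^n}$, with $x\in X$ and $h\in\Gamma^n$. We say that $X$ has \emph{order at most $k$} if $(x,x',\dots,x')\in C^{k+1}(X)$ implies $x=x'$. Such systems are distal. The property passes to factors and to minimal subsystems of countable products.

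We use the standard language of nilspaces \cite{acs,candela,gmv}.
\begin{itemize}
\item A \emph{polynomial of degree $\leq d$} on a nilspace is a map to an abelian group whose alternating sum on every $(d+1)$-cube vanishes.
\item $\cD_d(A)$ denotes the abelian group $A$, with the polynomial maps $\{0,1\}^n\to A$ of degree at most $d$ as cubes.
\item A \emph{degree $d$ extension} by $A$ is a principal $A$-bundle in which the cubes above each cube form a coset of the cubes of $\cD_d(A)$.
\item A \emph{free} nilspace is a finite product of spaces $\cD_j(\R)$ and $\cD_j(\Z)$.
\item A compact nilspace has \emph{finite rank} if its structure groups are Lie. A \emph{finite rank factor} is a continuous fibration onto such a nilspace. It need not be $\Gamma$-equivariant.
\end{itemize}

\begin{proposition}[Basic facts about nilspaces]\label{facts}\
\begin{itemize}
\item[(i)] \cite{hkm,ggy,gmv} A minimal system $X$ of order at most $k$ is a compact $k$-step nilspace on which $\Gamma$ acts by translations. Its canonical factor $\ZZ^j(X)$ is its maximal factor of order at most $j$. This is a degree $j$ extension of $\ZZ^{j-1}(X)$ by a compact abelian group $K_j$ that commutes with $\Gamma$. The group generated by the diagonal and face actions of $\Gamma$ acts minimally on $C^n(X)$.
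\item[(ii)] \cite{acs,candela,morph} A compact nilspace is the inverse limit of a sequence of finite rank factors $N_n$. Every continuous morphism from it to a finite rank nilspace factors through some $N_n$.
\item[(iii)] \cite{acs,candela} A continuous $\T$-valued polynomial of degree $\leq d$ on a compact nilspace is constant if its oscillation is sufficiently small in terms of $d$.
\item[(iv)] \cite[Theorem 4.1]{free} A continuous degree $d$ extension of a free nilspace of step at most $d$, by a compactly generated abelian Lie group, has a section that is a continuous morphism.
\item[(v)] \cite[\S3]{free} A continuous $\T$-valued polynomial of degree $\leq d$ on a free nilspace is the reduction of a real polynomial of weight $\leq d$. Here the coordinates on $\cD_j(\R)$ and $\cD_j(\Z)$ have weight $j$.
\end{itemize}
\end{proposition}

\begin{proposition}[Topological models]\label{models}\
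\begin{itemize}
\item[(i)] Every ergodic system of order at most $k$ is isomorphic to a minimal system of order at most $k$ with an invariant measure.
\item[(ii)] A minimal system of order at most $k$ is uniquely ergodic, and has order at most $k$ as a measure-preserving system.
\item[(iii)] A measurable factor map between two such minimal systems agrees almost everywhere with a continuous one.
\end{itemize}
\end{proposition}

\begin{proof}
Part (i) is \cite[Theorem 5.11]{cs}. For (ii), see Theorem D and \S2 of \cite{ajs}.

For (iii), let $X\to X'$ be a measurable factor map, and let $M$ be the support of its graph joining. It is transitive and distal, hence minimal, and it has order at most $k$. The distal extension $M\to X$ has a relatively invariant measure whose fibre measures have full support \cite{glasner}. Integrating these gives an invariant measure on $M$, which by (ii) is the graph joining. So some fibre is a single point. By distality and minimality all fibres are single points, and $M$ is the graph of a continuous map.
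\end{proof}

Thus the measurable and topological categories are equivalent, and the two meanings of $\ZZ^j(X)$ agree. From now on a \emph{pointed system} is a minimal system of finite order with a base point.

\section{The spectrum of a system}\label{spec-sec}

We attach to each pointed system $(Y,y_0)$ of order at most $m$ a spectrum $P(Y)$ of order $m$, by induction on $m$. Write $S\subset\Gamma\times\R^I$ for its frame and $\cG=\cG(S)$. The induction carries two further properties, (A) and (B). Everything is trivial for $m=0$.

\subsection{Covers and charts}

The first property is as follows.

\smallskip
\noindent\textbf{(A)} \emph{For each $q\in I$ there is a continuous polynomial $\bar q(y,t)$ of degree $\leq\wt(q)$, depending on $y\in Y$ and on finitely many coordinates of smaller weight, such that $q(\gamma,t)=\bar q(T^\gamma y_0,t)$.}
\smallskip

The domains of these functions are defined recursively. Call a finite set $J\subset I$ \emph{admissible} if it contains the coordinates on which $\bar q$ depends, for each $q\in J$. Every finite set lies in an admissible one. For admissible $J$, or for $J=I$, put
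$$Y[J]\coloneqq\{(y,t)\in Y\times\R^J: t_q=\bar q(y,t)\bmod1\text{ for all }q\in J\}.$$
A cube in $Y[J]$ is a configuration that gives a cube in $Y$, and a cube in $\cD_{\wt(q)}(\R)$ for each $q\in J$. Each $\bar q$ is defined on $Y[J]$ for an admissible $J$ of smaller weights. For a pointed extension $(X,x_0)$ of $(Y,y_0)$ we define $X[J]$ by pulling back.

\begin{lemma}[Basic properties of covers]\label{covers}
Let $J$ be admissible.
\begin{itemize}
\item[(i)] The map $X[J]\to X$ is a covering. Cubes lift from $X$ to $X[J]$, and from $X[J]$ to $X[I]$. If $(x,t)$ is a cube in $X[J]$ and $x'$ is a cube in $X$ close to $x$, then the lift of $x'$ close to $(x,t)$ is a cube.
\item[(ii)] The map $(\gamma,t)\mapsto(T^\gamma x_0,t)$ sends $S$ to a dense subset of $X[I]$. It sends the cubes of $S$ to a dense set of cubes of $X[J]$.
\item[(iii)] The group $\cG$ acts on $X[I]$ by translations, via $g(x,t)=(T^{\gamma_g}x,gt)$. If $(x,t)$ and $(T^\gamma x,t')$ lie in $X[I]$, then $gt=t'$ for some $g\in\cG$ with $\gamma_g=\gamma$.
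\end{itemize}
\end{lemma}

\begin{proof}
Adjoin the coordinates in order of weight. Adjoining $t_q$ pulls back the covering $\R\to\T$ by $\bar q$. On a cube, $\bar q$ is a polynomial $\{0,1\}^n\to\T$ of degree at most $\wt(q)$, and we can lift its coefficients to $\R$. For the last claim of (i), the alternating sums of the new $t_q$ over faces of dimension $\wt(q)+1$ are integers close to zero, so they vanish.

By (A), $S$ is the set of $(\gamma,t)$ with $(T^\gamma x_0,t)\in X[I]$. The parallelepipeds in the orbit of $x_0$ are dense in $C^n(X)$, so (ii) follows from (i).

The set $X[I]$ is closed in $X\times\R^I$, so $\cG$ preserves it by (ii). If $c$ is an $n$-cube, then $(c,gc)$ is an $(n+1)$-cube, because $p_q$ has weight $\leq\wt(q)-1$. Thus $g$ is a translation.

We construct the element in (iii) one weight at a time. Suppose that $g\in\cG(S_{j-1})$ has been found. For $q\in I_j$, use \eqref{eigen} to write $q\circ g-q=p_q\bmod1$ with $p_q$ of weight $\leq j-1$. By density the same identity holds for $\bar q$, so $t'_q-t_q-p_q(t)$ is an integer. Add this integer to $p_q$. The resulting polynomials extend $g$ to $\cG(S_j)$ as required.
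\end{proof}

A \emph{chart} of $Y$ is a pair $(J,N)$, with $J$ admissible and $N$ a finite rank factor of $Y$, that has the following properties.
\begin{itemize}
\item The functions $\bar q$, $q\in J$, depend on $y$ only through its image in $N$. Thus $N[J]\subset N\times\R^J$ is defined.
\item There is an isomorphism from $N[J]$ to a free nilspace whose coordinates of weight $j$ are polynomials of weight $\leq j$ in $t$.
\item The image of $N[J]$ in $\R^J$ is defined by finitely many conditions $p(t)\in\Z$, with $p$ a polynomial.
\end{itemize}
The second inductive property is as follows.

\smallskip
\noindent\textbf{(B)} \emph{For every finite $J_0\subset I$ and every finite rank factor $N_0$, there is a chart $(J,N)$ such that $J\supset J_0$ and $Y\to N_0$ factors through $N$.}
\smallskip

In the next subsection we assume (A) and (B) for $Y$.

\subsection{Phases and characters}

\begin{proposition}[Polynomials on covers]\label{polys}
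If $f\colon Y[J]\to\T$ is a continuous polynomial of degree $\leq d$, then its restriction to $S$ lies in $\cT_d(S)$.
\end{proposition}

\begin{proof}
We may assume that $(J,N)$ is a chart, and we identify $N[J]$ with a free nilspace $F$. Let $C\subset F$ be the compact set on which all coordinates lie in $[0,d+1]$. Write $Y$ as an inverse limit of finite rank factors $N_n$ lying above $N$.

For large $n$, the function $f$ has small oscillation on each fibre of $Y[J]\to N_n[J]$ that lies above $C$. These fibres are compact nilspaces, so $f$ is constant on them by Proposition \ref{facts}(iii). Hence the polynomial
$$f^*(y,y',t)\coloneqq f(y,t)-f(y',t)$$
on $Y[J]\times_{N_n[J]}Y[J]$ vanishes above $C$.

This fibre product maps to $F$ by a fibration. So the $(d+1)$-cube $\epsilon\mapsto u+|\epsilon|v$ of $F$ lifts to it with any prescribed last vertex. Therefore, if $f^*$ vanishes above $u,u+v,\dots,u+dv$, then it vanishes above $u+(d+1)v$. Taking $v$ to be plus or minus a coordinate vector, and treating the coordinates one at a time, we find that $f^*=0$.

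Thus $f$ is a polynomial on $N_n[J]$. Now pass to a chart above $(J,N_n)$ and apply Proposition \ref{facts}(v).
\end{proof}

Let $d\geq\max(m,1)$. Let $X$ be a pointed system of order at most $d$ which is a principal $K$-bundle over $Y$, where the compact abelian group $K$ commutes with $\Gamma$. A function $f$ on $X[J]$ has \emph{frequency} $\xi\in\hat K$ if
$$f(x+\kappa,t)=f(x,t)+\xi(\kappa)\qquad\text{for all }\kappa\in K.$$
A phase $q$ \emph{extends to $X$} if $q(\gamma,t)=\bar q(T^\gamma x_0,t)$ for a continuous function $\bar q$ on some $X[J]$. Let $P_d(X/Y)$ be the group of phases in $\cP_d(S)$ that extend to $X$.

\begin{proposition}[Phases represent characters]\label{chars}\
\begin{itemize}
\item[(i)] The elements of $P_d(X/Y)$ are exactly the restrictions to $S$ of the continuous polynomials of degree $\leq d$ on covers $X[J]$ that have a frequency.
\item[(ii)] The frequency gives an exact sequence
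$$0\to\cT_d(S)\to P_d(X/Y)\to\hat K\to0.$$
\end{itemize}
\end{proposition}

\begin{proof}
Let $q\in P_d(X/Y)$. By Lemma \ref{covers}(ii), $\bar q$ is a polynomial of degree $\leq d$, and for each $g\in\cG$ the function $\bar q\circ g-\bar q$ depends on $t$ alone. Hence $\bar q(x+\kappa,t)-\bar q(x,t)$ is $\cG$-invariant. By Lemma \ref{covers}, $\cG$ has a dense orbit, so this difference is a constant $\xi(\kappa)$. Clearly $\xi$ is a continuous character.

Conversely, let $f$ be a continuous polynomial of degree $\leq d$ with a frequency, and let $g\in\cG$. As $g$ is a translation, $f\circ g-f$ has degree $\leq d-1$. It is $K$-invariant and involves finitely many coordinates, so it is a polynomial on some $Y[J']$. Proposition \ref{polys} gives \eqref{eigen}, which proves (i). The same proposition shows that the phases of frequency zero are those in $\cT_d(S)$.

It remains to represent a given $\xi\in\hat K$. Dividing by $\ker\xi$, we may assume that $K\leq\T$ and that $\xi$ is the inclusion. We first claim:
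\begin{equation}\label{altsum}
\text{if $c$ and $c+\theta$ lie in $C^{d+1}(X)$, then }\sum_\epsilon(-1)^{|\epsilon|}\theta_\epsilon=0.
\end{equation}
Here $\theta\in K^{\{0,1\}^{d+1}}$. Addition of $\theta$ commutes with the minimal action on $C^{d+1}(X)$ from Proposition \ref{facts}(i). So the set $A$ of $\theta$ for which $c+\theta$ is a cube does not depend on the cube $c$, and it is a closed subgroup. Taking $c$ constant shows that $A$ is preserved by composition with the maps $\pi_L$ that set the coordinates in $L\subset\{1,\dots,d+1\}$ to zero. Hence
$$\sum_L(-1)^{|L|}\,\theta\circ\pi_L\in A.$$
This configuration vanishes except at the last vertex, where it equals the alternating sum of $\theta$ up to sign. Since $X$ has order at most $d$, we obtain \eqref{altsum}.

Let $W=X\times_K\T$. Declare its cubes to be the configurations $c+\theta$, with $c$ a cube of $X$ and $\theta$ a cube of $\cD_d(\T)$. By \eqref{altsum}, $W$ is a degree $d$ extension of $Y$ by $\T$. So it is a compact $d$-step nilspace, and $\T$ lies in its last structure group.

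Write $W$ as an inverse limit of finite rank factors $W_n$. The kernels of the actions of $\T$ on the $W_n$ decrease to the trivial group, so one of them is trivial. For this $n$, the map $W_n\to W_n/\T$ is a degree $d$ extension. By (B) and Proposition \ref{facts}(ii), the morphism $Y\to W_n/\T$ factors through $N$ for some chart $(J,N)$.

Pull this extension back to the free nilspace $N[J]$. By Proposition \ref{facts}(iv) it has a section that is a continuous morphism. The difference between the image of $x$ in $W_n$ and this section is a continuous polynomial of degree $\leq d$ on $X[J]$, with frequency $\xi$.
\end{proof}

\subsection{Closing the induction}

Let $X$ be a pointed system of order at most $m+1$. Put $Y=\ZZ^m(X)$ and $K=K_{m+1}$. We define $P(X)$ by appending the group
$$P_{m+1}\coloneqq P_{m+1}(X/Y)$$
to $P(Y)$. Proposition \ref{chars} gives (A), and it gives
\begin{equation}\label{dual}
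D_{m+1}\cong\hat K,
\end{equation}
which is countable.

Suppose that $q\in P_{m+1}\cap\cP_m(S)$. Then $\bar q$ has degree $\leq m$. The configuration equal to $(x+\kappa,t)$ at one vertex and to $(x,t)$ at the others is an $(m+1)$-cube. So $\bar q$ has frequency zero, and $q\in\cT_{m+1}(S)$. Thus $P(X)$ is a spectrum.

We now verify (B) for $X$. Let $N$ be a finite rank factor of $X$, with $m$-step factor $N^-$ and last structure group $K_N$. Pull the extension $N\to N^-$ back to a chart of $Y$ above $N^-$, and split it by Proposition \ref{facts}(iv). This shows that every character of $K_N$ is the frequency of some $q\in I_{m+1}$ for which $\bar q$ depends on $x$ only through $N$. Every character of $K$ factors through some $K_N$. By Proposition \ref{chars}(ii), it follows that every $\bar q$ with $q\in I_{m+1}$ depends on $x$ only through a finite rank factor.

Given $J_0$ and $N_0$, we can therefore choose a finite rank factor $N$ above $N_0$, and a finite set $J^+\subset I_{m+1}$ containing $J_0\cap I_{m+1}$, with two properties. First, the $\bar q$ with $q\in J^+$ depend on $x$ only through $N$. Second, their frequencies $\xi_q$ generate $\hat K_N$.

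Choose a chart $(J',N')$ of $Y$ above $N^-$, such that $J'$ contains $J_0\setminus J^+$ and all coordinates used by these $\bar q$. Replace $N$ by $N\times_{N^-}N'$, which is again a finite rank factor of $X$. Put $F'=N'[J']$ and $J=J'\cup J^+$.

By Proposition \ref{facts}(iv) we have $N[J']\cong F'\times\cD_{m+1}(K_N)$. By Proposition \ref{facts}(v), in these coordinates
$$\bar q(u,\kappa)=p_q(u)+\xi_q(\kappa)\qquad(q\in J^+),$$
with $p_q$ a polynomial of weight $\leq m+1$. The map $(\xi_q)_{q\in J^+}$ embeds $K_N$ in $\T^{J^+}$. Let $\tilde K\leq\R^{J^+}$ be the preimage of its image. Then
$$(u,\kappa,t)\mapsto\big(u,\ (t_q-p_q(u))_{q\in J^+}\big)$$
is an isomorphism from $N[J]$ to $F'\times\cD_{m+1}(\tilde K)$. The group $\tilde K$ is defined by the integrality of finitely many linear forms, and a linear map carries it to some $\Z^a\times\R^b$. Hence $(J,N)$ is a chart. This completes the induction.

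\section{Conclusion of the argument}\label{concl-sec}

\subsection{From phases to systems}

\begin{proposition}[Realizing a phase]\label{realize}
Let $Y$ be a pointed system of order at most $m$, with frame $S$. Let $d\geq\max(m,1)$ and $q\in\cP_d(S)$. Then there is a principal $\T$-bundle $W_q\to Y$, with a base point $w_0$ and an action of $\Gamma$ commuting with $\T$, such that:
\begin{itemize}
\item[(i)] $q$ extends to a continuous function on some $W_q[J]$ whose frequency is the identity;
\item[(ii)] the orbit closure of $w_0$ is minimal of order at most $d$.
\end{itemize}
\end{proposition}

\begin{proof}
Choose an admissible $J$ such that $q$ depends only on $\gamma$ and $t_J$. For $s=(T^{\gamma}y_0,t)\in Y[J]$, write $q(\gamma,s)$ for $q(\gamma,t)$. Consider the triples $(\gamma,s,s')\in\Gamma\times Y[J]^2$ in which $s$ and $s'$ lie above points $y$ and $T^\gamma y$. We claim that there is a continuous function $c$ on these triples with
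\begin{equation}\label{groupoid}
c(\gamma,s,s')=q(\gamma_0+\gamma,s')-q(\gamma_0,s)\qquad\text{whenever }y=T^{\gamma_0}y_0 .
\end{equation}
Such triples are dense, so it suffices to construct $c$ near a given triple.

Lift $s$ and $s'$ to points $\tilde s,\tilde s'$ of $Y[I]$. By Lemma \ref{covers}(iii), choose $g$ with $\gamma_g=\gamma$ and $g\tilde s=\tilde s'$. Write $q\circ g-q=p\bmod 1$ with $p$ a polynomial. Let $J'\supset J$ be admissible and contain the variables of $p$ and those of the $J$-coordinates of $g$. Let $\sigma$ be the local section of the covering $Y[J']\to Y[J]$ that passes through the image of $\tilde s$. If $(\gamma,s_1,s_1')$ is near our triple, then $s_1'$ is the image of $g\sigma(s_1)$ in $Y[J]$. So $c(\gamma,s_1,s'_1)\coloneqq p(\sigma(s_1))$ satisfies \eqref{groupoid}. This proves the claim.

By density, $c(\gamma+\gamma',s,s'')=c(\gamma,s,s')+c(\gamma',s',s'')$. Let $W_q$ be the quotient of $Y[J]\times\T$ by the relation $(s,\theta)\sim(s',\theta+c(0,s,s'))$. Put
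$$T^\gamma[s,\theta]=[s',\theta+c(\gamma,s,s')],\qquad w_0=[(y_0,0),q(o)].$$
Then $T^\gamma w_0=[s,q(\gamma,s)]$ for every $s$ above $T^\gamma y_0$. So the function $\bar q([s,\theta],s)\coloneqq\theta$ gives (i).

The system $W_q$ is distal, so the orbit closure of $w_0$ is minimal. Suppose that $(w,w',\dots,w')$ is a $(d+1)$-cube in it. Since $d\geq m$, the points $w$ and $w'$ lie above the same $y\in Y$. Fix $s\in Y[J]$ above $y$.

Approximate the cube by parallelepipeds in the orbit of $w_0$, and lift their images in $Y$ to points of $Y[J]$ near $s$. By Lemma \ref{covers}(i) these lifts come from cubes of $S$, so the alternating sum of $q$ on them vanishes. In the limit $\bar q(w,s)=\bar q(w',s)$, and hence $w=w'$.
\end{proof}

\begin{proposition}[Existence]\label{exist}
Every spectrum $P$ of order $k$ equals $P(X)$ for some pointed system $X$ of order at most $k$.
\end{proposition}

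\begin{proof}
By induction, $(P_1,\dots,P_{k-1})=P(Y)$ for a pointed system $Y$ of order at most $k-1$. Let $S$ be its frame. Choose representatives $q_1,q_2,\dots\in P_k$ for the elements of $D_k$. Let $X$ be the orbit closure of the base point in the fibre product of the $W_{q_n}$ over $Y$.

Then $X$ is minimal of order at most $k$. As a minimal subset of a group extension, it is a principal bundle over $Y$ under its stabilizer $K\leq\prod_n\T$. The frequencies of the $q_n$ are the coordinate characters, which generate $\hat K$. By Proposition \ref{chars}(ii), $P_k=P_k(X/Y)$.

It remains to show that $\ZZ^{k-1}(X)=Y$. This is trivial for $k=1$, so let $k\geq2$. The factor $\ZZ^{k-1}(X)$ lies between $X$ and $Y$. By minimality, the group of $\kappa\in K$ for which $x$ and $x+\kappa$ have the same image in it does not depend on $x$. So $\ZZ^{k-1}(X)=X/K'$ for a closed subgroup $K'\leq K$.

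Let $\xi\in\hat K$ vanish on $K'$. Apply Proposition \ref{chars} to $X/K'$ with $d=k-1$. It gives a phase $q\in\cP_{k-1}(S)$ that extends to $X$ with frequency $\xi$. Then $q\in P_k\cap\cP_{k-1}(S)$, so $q\in\cT_k(S)$ by Definition \ref{spec-def}(ii). Hence $\xi=0$, and $K'=K$.
\end{proof}

\subsection{Factor maps}

\begin{proposition}[Functoriality]\label{functor}
Let $X$ and $X'$ be pointed systems of order at most $k$. There is a pointed factor map $X\to X'$ if and only if $P(X')\leq P(X)$.
\end{proposition}

\begin{proof}
We induct on $k$. Put $Y=\ZZ^{k-1}(X)$ and $Y'=\ZZ^{k-1}(X')$. Under either hypothesis, induction gives a pointed factor map $Y\to Y'$ and an inclusion $I'\subset I$ of the coordinates of weight less than $k$. By density, the functions $\bar q$ for $q\in I'$ are compatible with this map.

Suppose that $X\to X'$ is a pointed factor map. It is a nilspace morphism, so it is equivariant for a homomorphism $K_k\to K'_k$. For $q\in P'_k$, the pullback of $\bar q$ is therefore a continuous polynomial of degree $\leq k$ with a frequency. By Proposition \ref{chars}(i), $q\in P_k$.

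Conversely, suppose that $P'_k\subset P_k$. Let $M$ be the orbit closure of $(x_0,x'_0)$ in $X\times X'$. Each $q\in P'_k$ extends to both $X$ and $X'$, and by density the two extensions agree on $M[I]$. Suppose that $(x,x')$ and $(x,x'')$ lie in $M$. Then $x''=x'+\kappa$ for some $\kappa\in K'_k$, and the frequency of every $q\in P'_k$ vanishes at $\kappa$. By \eqref{dual}, $\kappa=0$. So $M$ is the graph of a factor map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{exist} we may write $P=P(X)$. Let $S\subset\Gamma\times\R^I$ be its frame.

The projection $X[I]\to\R^I$ is closed, because $X$ is compact. It is injective, because by (B) the point $t$ determines the image of $x$ in every finite rank factor. Its image lies in $\bar S$ by Lemma \ref{covers}(ii). It contains $\bar S$ by the third property of charts. Thus $X[I]\cong\bar S$.

The map $X[I]\to X$ is an open surjection. By Lemma \ref{covers}(iii), its fibres are the orbits of $\cN(S)$, and $\cG(S)\to\Gamma$ is onto. Hence $X(P)\cong X$ as pointed systems. Parts (i)--(iv) now follow from Propositions \ref{models} and \ref{functor} and from \eqref{dual}.

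Next let $(x,\tau)\in X[I]$. We claim that the spectrum of $(X,x)$ is $P^\tau$. The description of $P_j$ in Proposition \ref{chars}(i) uses the base point only to restrict and normalize the functions $\bar q$. So, by induction on $j$, moving the base point to $x$ replaces $\bar q$ by $\bar q-\bar q(x,\tau)$, and the coordinate $t_q$ by $t_q-\tau_q$. By Lemma \ref{covers}(iii), the new frame is $\{(\gamma_g,g\tau-\tau):g\in\cG(S)\}$. The new phase takes the value $\bar q(g(x,\tau))-\bar q(x,\tau)$ at such a point. This is \eqref{rebase}, which proves the claim.

Finally, a measurable factor map $X(P)\to X(P')$ is continuous by Proposition \ref{models}(iii), and it is determined by the image of the base point. Part (v) follows from (iv) and the claim.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dict}]
Part (i) is ordinary Pontryagin duality.

For (ii), the $D_j$ are finitely generated exactly when $X$ has finite rank. In that case the translation group of $X$ is a filtered nilpotent Lie group whose orbits are open and are filtered nilmanifolds \cite{acs,candela,gmv}. It contains the minimal action of $\Gamma$, so it is transitive. Conversely, if $X$ is a nilsystem, then the identity map is a morphism from $X$ to a filtered nilmanifold. By Proposition \ref{facts}(ii) it factors through a finite rank factor of $X$, so $X$ has finite rank. The same argument shows that a finite join of nilsystem factors has finite rank.

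For (iii), an increasing sequence of factors generates $X$ if and only if every character of every $K_j$ comes from one of them. Combine this with (ii) and Theorem \ref{main}(iv).
\end{proof}

\section{Conze--Lesigne systems}\label{cl-sec}

Fix a countable group $E\leq\hat\Gamma$. Let $\Lambda=\Z^E$ be the kernel of $\tilde\Gamma\to\Gamma$. The group $\cG(\tilde\Gamma)$ is $\tilde\Gamma$ itself, acting by translations. Each cover $Z[J]$ is a $\sigma$-compact locally compact abelian group in which $\tilde\Gamma$ has dense image.

A $\Lambda$-invariant element of $\cT_d(\tilde\Gamma)$ extends continuously to $Z$. In particular, a character of $\Gamma$ that lies in some $\cT_d(\tilde\Gamma)$ belongs to $E$.

\subsection{Classification}

A phase of degree $\leq1$ restricts to an affine map on $\Lambda$ in finitely many coordinates. So it is a character of $\Gamma$ plus an element of $\cT_1$. Hence the image of $\cP_1$ in $\cQ(E)$ is $\hat\Gamma/E$, and Definition \ref{spec-def}(ii) reads $D\cap(\hat\Gamma/E)=0$.

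Formula \eqref{rebase} gives $q^\tau=q+B_q(\cdot,\tau)$ up to a constant. If $q\in\cT_2$, or if $\tau$ comes from $\tilde\Gamma$, then $B_q(\cdot,\tau)\in\cT_1$. So $c_z$ is well defined, it is additive in $z$, and it vanishes on the image of $\Gamma$. Theorem \ref{second}(i) and (ii) are now the case $k=2$ of Theorem \ref{main}.

\subsection{The exact sequence}

Call $q\in\cP_2(\tilde\Gamma)$ \emph{reduced} if it vanishes on $\Lambda$. Every class in $\cQ(E)$ has a reduced representative, because $q|_\Lambda$ is the reduction of a real quadratic polynomial in finitely many variables.

If $q$ is reduced and $\lambda\in\Lambda$, then $B_q(\lambda,\cdot)$ vanishes on $\Lambda$ and lies in $\cT_1$. So it belongs to $E$. Thus there are $b_a\in E$, almost all zero, such that
$$q(u+\lambda)=q(u)+\sum_{a\in E}\lambda_a\,b_a(\gamma_u).$$
Let $L$ be the free abelian group with basis $(e_a)_{a\in E}$, and put
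$$\beta(q)\coloneqq\sum_a e_a\otimes b_a\in L\otimes E.$$

The reduced elements of $\cT_2$ are the integer combinations of the functions $t_a$, $t_at_b$ and $\binom{t_a}{2}$. We have
$$\beta(t_a)=0,\qquad\beta(t_at_b)=e_a\otimes b+e_b\otimes a,\qquad\beta\Big(\binom{t_a}2\Big)=e_a\otimes a .$$
These lie in the kernel of $L\otimes E\to\Alt E$. That kernel is generated by the elements $e_a\otimes a$ and the elements $r\otimes b$, where $r=\sum r_ae_a$ maps to zero in $E$. Moreover $r\otimes b=\beta\big((\sum_a r_at_a)t_b\big)$. So the kernel is exactly the image under $\beta$ of the reduced elements of $\cT_2$.

Therefore $\omega(q)\coloneqq\sum_a a\wedge b_a$ is well defined on $\cQ(E)$. Also, by changing $q$ within its class, we can make $\beta(q)$ any prescribed lift of $\omega(q)$.

In particular, $\omega(q)=0$ if and only if the class has a $\Lambda$-invariant representative, that is, one in $\Quad_E(\Gamma)$. By Proposition \ref{polys}, $\Quad_E(\Gamma)\cap\cT_2=\Quad(Z)$. This gives the exact sequence.

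Suppose now that $q$ is reduced with $\beta(q)=\sum_ie_{a_i}\otimes b_i$. Define $h$ by
\begin{equation}\label{hdef}
B_q(u,v)=h(u)(\gamma_v)+\sum_it_{b_i}(u)t_{a_i}(v).
\end{equation}
As a function of $v$, the difference between $B_q(u,v)$ and the sum lies in $\cT_1$ and vanishes on $\Lambda$. So $h(u)\in E$. The map $h$ is a homomorphism, and the symmetry of $B_q$ is equivalent to \eqref{skew}.

Conversely, let $h$ satisfy \eqref{skew}. Taking $u=\lambda\in\Lambda$ gives
\begin{equation}\label{hlat}
h(\lambda)=\sum_i(\lambda_{a_i}b_i-\lambda_{b_i}a_i).
\end{equation}
So the right-hand side of \eqref{hdef} is a symmetric bilinear form that involves finitely many coordinates and vanishes on $\Lambda\times\Lambda$. Since $\T$ is divisible, this form equals $B_q$ for some $q$ depending on the same coordinates. After subtracting a real affine function of $t$, the phase $q$ is reduced, and $\omega(q)=\sum_ia_i\wedge b_i$. This proves Theorem \ref{second}(iii).

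For (iv), first suppose that $\omega(D)=0$. Then each class in $D$ is represented by a quadratic map on $\Gamma$. These maps extend to continuous quadratic polynomials on $X(E,D)$, and together with $E$ they separate points.

Conversely, a measurable polynomial of degree $\leq2$ on $X(E,D)$ defines a factor map to a minimal system of quadratic maps $\Gamma\to\T$, which has order at most $2$. So it is continuous by Proposition \ref{models}(iii), and it restricts to an element of $P_2\cap\Quad_E(\Gamma)$. If such polynomials generate the system, then their frequencies generate $D$. Hence $\omega(D)=0$.

\subsection{The Conze--Lesigne equation}

Let $d\in D$ be represented by a reduced phase $q$, with $h$ as in \eqref{hdef}. Let $J$ be a finite set containing the $a_i$, the $b_i$ and the coordinates used by $q$. By the symmetry of $B_q$,
$$h(v)(\gamma_u)=B_q(u,v)-\sum_it_{a_i}(u)t_{b_i}(v).$$
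For each $u$, the right-hand side extends continuously to $v\in Z[J]$, by \eqref{hdef}. So $h$ extends to a continuous homomorphism $\bar h\colon Z[J]\to\hat\Gamma$. For $\tau\in Z[J]$ above $z$ we have
\begin{equation}\label{cz}
B_q(u,\tau)=\bar h(\tau)(\gamma_u)+\sum_it_{a_i}(u)\tau_{b_i},\qquad c_z(d)=\bar h(\tau)\bmod E.
\end{equation}

Let $\sigma\colon Z\to Z[J]$ be a Borel section. Use $\bar q(x,\sigma(z'))$ as a coordinate on the fibre above $z'$. This shows that $d\circ\rho$ is cohomologous to the cocycle
$$(\gamma,z')\mapsto\big(q(\cdot+u)-q\big)(\sigma(z')),$$
where $u\in\tilde\Gamma$ lies above $\gamma$ and satisfies $\sigma(z')+u=\sigma(T^\gamma z')$.

To compute the translate of this cocycle by $z$, we may use the section $z'+z\mapsto\sigma(z')+\tau$. The cocycle then changes by $B_q(u,\tau)$. The sum in \eqref{cz} is the coboundary of $z'\mapsto\sum_it_{a_i}(\sigma(z'))\tau_{b_i}$. Hence $d\circ(\rho(\cdot+z)-\rho)$ is cohomologous to the character $\bar h(\tau)$.

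A character of $\Gamma$ is a coboundary on $Z$ exactly when it lies in $E$. By the Moore--Schmidt theorem \cite{ms}, a $\hat D$-valued cocycle is a coboundary exactly when its composition with every $d\in D$ is one. Since $\Hom(\Gamma,\hat D)=\Hom(D,\hat\Gamma)$, the criterion in Theorem \ref{second}(v) follows.

If $D$ is a direct sum of cyclic groups, we may lift $c_z$ on each summand separately. Only the finite summands need an argument. So suppose that $nd=0$. Then $n\bar h$ takes values in the countable group $E$. By the Baire category theorem, it vanishes on an open subgroup $U$ of $Z[J]$. Since $\tilde\Gamma$ is dense, every $z\in Z$ is the image of $\tau+u$ for some $\tau\in U$ and $u\in\tilde\Gamma$. Then $\bar h(\tau)$ is a lift of $c_z(d)$ that is killed by $n$. This completes the proof of Theorem \ref{second}.

\begin{proof}[Proof of Corollary \ref{bounded}]
Suppose that $n\Gamma=0$. If $q$ is reduced, then $n^2B_q(u,v)=B_q(nu,nv)=0$, because $nu$ and $nv$ lie in $\Lambda$. Thus $n^2D\subset D\cap(\hat\Gamma/E)=0$. By Pr\"ufer's theorem $D$ is a direct sum of cyclic groups, and Theorem \ref{second}(v) applies.

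Suppose now that $\Gamma$ has unbounded exponent. Then $\Gamma$ has a quotient that is either $\Z$ or an infinite subgroup of $\Q/\Z$. Indeed, if $\Gamma$ is not torsion, this follows by considering a nonzero homomorphism to $\Q$. If $\Gamma$ is torsion, then $\hat\Gamma$ has an element of infinite order by the Baire category theorem. A counterexample for a quotient is also one for $\Gamma$. For $\Z$ we can use Rudolph's example \cite{rudolph}, \cite[\S5]{jst}. So we may assume that $\Gamma=R/\Z$, where $\Z\leq R\leq\Q$ and $R$ is not cyclic.

Call a character of $R$ \emph{real} if it has the form $r\mapsto\alpha r$ with $\alpha\in\R$. The real characters are the injective continuous image of $\R$ in the compact group $\hat R$. By the open mapping theorem they form a proper subgroup. As $\hat R$ is connected, this subgroup has Haar measure zero. So there is $\chi\in\hat\Q$ such that $r\mapsto\chi(sr)$ is not real for any nonzero $s\in\Q$.

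Write this character as $b_s$ plus a real character, where $b_s\in\hat\Gamma$. Let $a\colon\Gamma\to\T$ be the inclusion. Then $a$ and $b_s$ are linearly independent over $\Z$ for $s\neq0$.

Let $E$ be generated by $a$ and all the $b_s$. The functions $q_s=\chi(st_a^2)$ are phases of degree $\leq2$. They depend additively on $s$, and $\omega(q_s)=a\wedge b_{2s}$ has infinite order for $s\neq0$. So their classes form a group $D\cong\Q$ with $D\cap(\hat\Gamma/E)=0$.

As $\hat\Gamma$ is profinite, $\Hom(D,\hat\Gamma)=0$. The Conze--Lesigne equation for $X(E,D)$ would therefore force $c_z(q_1)=0$ for all $z$. The corresponding $\bar h$ would take values in $E$, and hence vanish on an open subgroup $U$ of $Z[J]$. By \eqref{skew} and density, the real form
$$t_a(u)t_{b_2}(v)-t_{b_2}(u)t_a(v)$$
would be integer-valued on $U\times U$. But $U$ contains the image of the connected group $\Hom(E,\R)$, on which $t_a$ and $t_{b_2}$ are independent linear forms. This is a contradiction.
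\end{proof}

\section{Some examples}\label{ex-sec}

\subsection{First example: the integers}

Let $\Gamma=\Z$, and let $\tilde E\leq\R$ be the preimage of $E\leq\T$. We claim that
$$\cQ(E)/(\T/E)\cong\Alt\tilde E .$$
For $\alpha,\beta\in\tilde E$ put
$$q_{\alpha,\beta}(n,t)=\alpha n\,t_\beta-\tfrac12\alpha\beta n^2 .$$
Its derivative in the direction $(n',t')$ is $\alpha n't_\beta+(t'_\beta-\beta n')\alpha n$ plus a constant. This lies in $\cT_1$, because $t'_\beta-\beta n'$ is an integer. So $q_{\alpha,\beta}$ is a phase, and its class is bilinear in $(\alpha,\beta)$.

With $l=\alpha n-t_\alpha\in\Z$ we have $q_{\alpha,\alpha}=t_\alpha^2/2-l/2\bmod1$, which lies in $\cT_2+\cP_1$. We thus get a homomorphism $\Alt\tilde E\to\cQ(E)/(\T/E)$. It lifts $\Alt\tilde E\to\Alt E$ up to sign, since $\omega(q_{\alpha,\beta})=\beta\wedge\alpha$.

The kernel of $\Alt\tilde E\to\Alt E$ is $1\wedge\tilde E$, and $q_{1,\beta}=\beta n^2/2\bmod 1$. These quadratics exhaust $\Quad_E(\Z)$ modulo affine maps. Such a quadratic lies in $\Quad(Z)+\hat\Gamma$ exactly when $\beta$ is rational, that is, when $1\wedge\beta=0$. The claim follows from Theorem \ref{second}(iii).

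The class $1\wedge\beta$ gives a skew shift. When $1,\alpha,\beta$ are linearly independent over $\Q$, the class $\alpha\wedge\beta$ gives a Heisenberg nilsystem.

\subsection{Second example: vector spaces over a finite field}

Let $\Gamma=\F_p^\omega$. A nonzero element of $\Alt E$ can be written as $\sum_ia_i\wedge b_i$ with all the $a_i$ and $b_i$ linearly independent. Choose $u\in\tilde\Gamma$ with $t_{a_1}(u)=1/p$ and with the other coordinates $t_{a_i}(u)$, $t_{b_i}(u)$ equal to zero.

If \eqref{skew} had a solution $h$, then \eqref{hlat} would give $h(pu)=b_1\neq0$. This is impossible, since $pE=0$. Hence $\omega=0$, and
$$\cQ(E)=\Quad_E(\Gamma)/\Quad(Z).$$
By Theorem \ref{second}(iv), every Conze--Lesigne $\F_p^\omega$-system is generated by quadratic polynomials. This is a known result (see \cite{btz} and the discussion in \cite[\S1.2]{jst}). Theorem \ref{second}(ii) says in addition when two such systems are isomorphic.

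\begin{thebibliography}{99}

\bibitem{abramov} L.~M. Abramov, \emph{Metric automorphisms with quasi-discrete spectrum}, Izv. Akad. Nauk SSSR Ser. Mat. 26 (1962).

\bibitem{ajs} E. Ackelsberg, A. Jamneshan, O. Shalom, \emph{Unique ergodicity of systems of finite order and the density finite sums theorem in arbitrary abelian groups}, arXiv:2611.09333.

\bibitem{acs} O. Antol\'in Camarena, B. Szegedy, \emph{Nilspaces, nilmanifolds and their morphisms}, arXiv:1009.3825.

\bibitem{bl} V. Bergelson, A. Leibman, \emph{Distribution of values of bounded generalized polynomials}, Acta Math. 198 (2007).

\bibitem{btz} V. Bergelson, T. Tao, T. Ziegler, \emph{An inverse theorem for the uniformity seminorms associated with the action of $\F_p^\infty$}, Geom. Funct. Anal. 19 (2010).

\bibitem{candela} P. Candela, \emph{Notes on nilspaces: algebraic aspects} and \emph{Notes on compact nilspaces}, Discrete Anal. (2017).

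\bibitem{morph} P. Candela, D. Gonz\'alez-S\'anchez, B. Szegedy, \emph{On nilspace systems and their morphisms}, Ergodic Theory Dynam. Systems 40 (2020).

\bibitem{free} P. Candela, D. Gonz\'alez-S\'anchez, B. Szegedy, \emph{Free nilspaces, double-coset nilspaces, and Gowers norms}, arXiv:2305.11233.

\bibitem{embed} P. Candela, D. Gonz\'alez-S\'anchez, B. Szegedy, \emph{A proof of the Jamneshan--Tao conjecture by embedding nilspaces in nilmanifolds}, arXiv:2611.17567.

\bibitem{cs} P. Candela, B. Szegedy, \emph{Nilspace factors for general uniformity seminorms, cubic exchangeability and limits}, Mem. Amer. Math. Soc. 287 (2023).

\bibitem{glasner} S. Glasner, \emph{Relatively invariant measures}, Pacific J. Math. 58 (1975).

\bibitem{ggy} E. Glasner, Y. Gutman, X. Ye, \emph{Higher order regionally proximal equivalence relations for general minimal group actions}, Adv. Math. 333 (2018).

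\bibitem{gt} B. Green, T. Tao, \emph{An inverse theorem for the Gowers $U^3(G)$ norm}, Proc. Edinb. Math. Soc. 51 (2008).

\bibitem{gtz} B. Green, T. Tao, T. Ziegler, \emph{An inverse theorem for the Gowers $U^{s+1}[N]$-norm}, Ann. of Math. 176 (2012).

\bibitem{gmv} Y. Gutman, F. Manners, P. Varj\'u, \emph{The structure theory of nilspaces I, II, III}, J. Anal. Math. 140 (2020); Trans. Amer. Math. Soc. 371 (2019); Adv. Math. 365 (2020).

\bibitem{hvn} P. Halmos, J. von Neumann, \emph{Operator methods in classical mechanics II}, Ann. of Math. 43 (1942).

\bibitem{hk} B. Host, B. Kra, \emph{Nonconventional ergodic averages and nilmanifolds}, Ann. of Math. 161 (2005).

\bibitem{hkm} B. Host, B. Kra, A. Maass, \emph{Nilsequences and a structure theorem for topological dynamical systems}, Adv. Math. 224 (2010).

\bibitem{jst} A. Jamneshan, O. Shalom, T. Tao, \emph{The structure of arbitrary Conze--Lesigne systems}, Commun. Amer. Math. Soc. 4 (2024).

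\bibitem{towers} A. Jamneshan, O. Shalom, T. Tao, \emph{Polynomial towers and inverse Gowers theory for bounded-exponent groups}, arXiv:2601.00961.

\bibitem{leibman} A. Leibman, \emph{A canonical form and the distribution of values of generalized polynomials}, Israel J. Math. 188 (2012).

\bibitem{ms} C. Moore, K. Schmidt, \emph{Coboundaries and homomorphisms for non-singular actions and a problem of H. Helson}, Proc. London Math. Soc. 40 (1980).

\bibitem{parry} W. Parry, \emph{Metric classification of ergodic nilflows and unipotent affines}, Amer. J. Math. 93 (1971).

\bibitem{rudolph} D. Rudolph, \emph{Eigenfunctions of $T\times S$ and the Conze--Lesigne algebra}, in Ergodic theory and its connections with harmonic analysis, Cambridge Univ. Press, 1995.

\bibitem{szegedy} B. Szegedy, \emph{On higher order Fourier analysis}, arXiv:1203.2260.

\bibitem{ziegler} T. Ziegler, \emph{Universal characteristic factors and Furstenberg averages}, J. Amer. Math. Soc. 20 (2007).

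\bibitem{zimmer} R. Zimmer, \emph{Extensions of ergodic group actions}, Illinois J. Math. 20 (1976).

\end{thebibliography}

\end{document}
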